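\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
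\newtheorem{lemmadef}[theorem]{Lemma-Definition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Compactified Jacobians, minimal models and Kodaira's table in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compactified Jacobians, N\'eron models, minimal models, abelian fibrations.}
\subjclass[2020]{14H40, 14K05, 14D06, 14E30.}

\begin{abstract}
We determine the components and multiplicities of the special fibre of the minimal model of any torsor under an abelian variety over $\CC((t))$. Kodaira's bound $6$ on the multiplicities in a non-multiple elliptic fibre is replaced, in every dimension, by $60$ if the fibre has a reduced component and by $1260$ in general. Both bounds are sharp.

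We deduce exactly when the N\'eron model lies in a minimal model, and when a V-compactified Jacobian of a one-parameter family of planar curves has canonical singularities. We also answer a question of Koll\'ar. Finally, we bound the pluricanonical systems needed to define an Iitaka fibration over a curve with abelian fibres, independently of the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares three ways of filling in a degenerating family of Jacobians: the compactified Jacobian, the N\'eron model, and the minimal model in the sense of Mori. The last two make sense for any abelian variety, and most of our results hold in that generality.

For elliptic curves the picture is classical. The N\'eron model is the smooth locus of the minimal model, and the special fibre of the latter appears in Kodaira's table \cite{Kod}. In particular, the multiplicities in a non-multiple fibre are at most $6$, and its log canonical threshold takes one of eight values. These two finiteness statements underlie much of the theory of elliptic surfaces.

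In higher dimension, Fava--Pagani--Viviani \cite{FPV} attach a compactified Jacobian to every V-stability condition on a family of reduced curves. For planar singularities they prove that it is flat with reduced fibres, and that the fibres of the corresponding stack have trivial dualizing sheaf. It is therefore a natural candidate for a minimal model. To test this candidate one needs to know which divisors appear on a minimal model.

Minimal models of abelian varieties exist in characteristic zero, and Koll\'ar \cite{Kol} proved that their smooth locus is either the N\'eron model or just the generic fibre. He gave examples of both behaviours. He also asked \cite[(6.3)]{Kol} whether a fibre whose multiplicities have no common factor must have a reduced component, as it does in Kodaira's table.

Some related problems are well understood. Degenerations of abelian surfaces were studied by Ueno \cite{Uen}, and general singular fibres of Lagrangian fibrations by Hwang--Oguiso \cite{HO}. For \emph{log} minimal models, where the reduced fibre is added as a boundary, the relevant invariants were studied by Halle--Nicaise \cite{HN} and Nicaise--Xu \cite{NX}. The minimal model itself is governed by a different minimization problem, which we solve here.

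\subsection*{The results}

Set $K=\CC((t))$ and $K_N=\CC((t^{1/N}))$. Let $A$ be an abelian variety of dimension $g\geq 1$ over $K$, and let $P$ be an $A$-torsor. Edixhoven \cite{Edi} attaches to $A$ rational numbers $j_1,\ldots,j_g\in[0,1)$, called the \emph{jumps} (see Lemma-Definition~\ref{LD:jumps}). The eigenvalues of the monodromy are the $\exp(\pm2\pi\sqrt{-1}\,j_i)$. Writing $\{x\}$ for the fractional part of $x$, we put
\[
c(N):=\sum_{i=1}^g\{Nj_i\},\qquad c:=c(1).
\]
The number $c$ is Chai's \emph{base change conductor} \cite{Cha}. We say that $N\geq1$ is \emph{admissible} if $P(K_N)\neq\emptyset$, and we define
\begin{equation}\label{E:beta}
\beta:=\max_{N\text{ admissible}}\frac{1-c(N)}{N},\qquad
M:=\Big\{N\text{ admissible}:\ \frac{1-c(N)}{N}=\beta\Big\}.
\end{equation}

Our first result builds the special fibre of a minimal model from N\'eron models over finitely many extensions of $K$.

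\begin{theoremalpha}\label{ThmA}
(Theorem~\ref{T:comp} and Corollary~\ref{C:Neron}). Let $\cP$ be a minimal model of $P$, with special fibre $\cP_o$.
\begin{enumerate}
\item The set of multiplicities of the components of $\cP_o$ is $M$.
\item For $N\in M$, the components of multiplicity $N$ correspond bijectively to the Galois orbits of components of the special fibre of the N\'eron model of $P_{K_N}$.
\item The log canonical threshold $\lct(\cP,\cP_o)$ equals $\beta$.
\item If $P=A$, then the N\'eron model of $A$ is an open subset of $\cP$ if and only if $c<1$.
\end{enumerate}
\end{theoremalpha}

The order of the semisimple part of the monodromy is unbounded as $g$ grows. Nevertheless, the finiteness statements in Kodaira's table persist, with constants that do not depend on $g$.

\begin{theoremalpha}\label{ThmB}
(Theorem~\ref{T:table}, Proposition~\ref{P:Kollar} and Example~\ref{Ex:sharp}). Let $d$ be the greatest common divisor of the multiplicities of $\cP_o$.
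\begin{enumerate}
\item If $\cP_o$ has a component of multiplicity $N$, then $N\cdot\lct(\cP,\cP_o)$ is one of the $35$ numbers listed in \eqref{E:B}.
\item The largest multiplicity is at most $60$ times the smallest one, and at most $1260\,d$. Both bounds are attained with $d=1$.
\item If $\cP_o$ has a reduced component, then $A$ has unipotent rank at most $5$.
\item The condition $d=1$ forces a reduced component when $g\leq2$, but for no $g\geq3$.
\end{enumerate}
\end{theoremalpha}

Part (4) answers Koll\'ar's question. We can now return to compactified Jacobians.

\begin{theoremalpha}\label{ThmC}
(Theorems~\ref{T:cJ} and \ref{T:ADE}). Let $X\to\Spec\CC[[t]]$ be a family of connected reduced curves with planar singularities and smooth generic fibre of positive genus. Let $\ov J$ be any V-compactified Jacobian space of the family, and let $c$ be the base change conductor of the Jacobian of $X_K$.
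\begin{enumerate}
\item $\ov J$ has canonical singularities if and only if the surface $X$ has at worst Du Val singularities and $c<1$.
\item If $X$ is regular, this happens if and only if every singularity of the special fibre appears in the following table and the sum of their weights is less than $1$.
\end{enumerate}
\begin{equation}\label{E:ADE}
\renewcommand{\arraystretch}{1.3}
\begin{array}{cccccccc|ccccc|ccc}
A_1&A_2&A_3&A_4&A_5&A_6&A_7&A_8&D_4&D_5&D_6&D_7&D_8&E_6&E_7&E_8\\ \hline
0&\frac16&\frac14&\frac25&\frac12&\frac9{14}&\frac34&\frac89&\frac13&\frac12&\frac35&\frac34&\frac67&\frac23&\frac79&\frac{14}{15}
\end{array}
\end{equation}
\end{theoremalpha}

We end with a global application. On a projective surface of Kodaira dimension one, $|mK|$ defines the elliptic fibration for every $m\geq14$ \cite{KU}. The higher-dimensional bounds of Fujino--Mori \cite{FM} and Birkar--Zhang \cite{BZ} depend on a middle Betti number attached to the fibre. For abelian fibres they therefore depend on the dimension. Over a curve we remove this dependence.

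\begin{theoremalpha}\label{ThmD}
(Theorem~\ref{T:Iitaka}). There is an absolute constant $m_0$ with the following property. Let $Y$ be a smooth complex projective variety, of any dimension, with $\kappa(Y)=1$. Assume that the geometric generic fibre of its Iitaka fibration is birational to an abelian variety. Then $|mK_Y|$ defines the Iitaka fibration for every $m\geq m_0$.
\end{theoremalpha}

Several ingredients of the proofs are due to others. Theorem~\ref{ThmA} rests on N\'eron's description of the components of his model as those where an invariant form has minimal order \cite[Sec.~4.3]{Neron}, which we apply over all the fields $K_N$ at once. The relation between $c$ and log discrepancies goes back to \cite{HN}. Automorphisms of abelian varieties of age less than one were studied by Koll\'ar--Larsen \cite{KL}, and Lemma~\ref{L:blocks} is a computation of the same kind. The weights in \eqref{E:ADE} are values of the spectral genus of Eriksson--Freixas i Montplet \cite{EF}. The height inequality in Lemma~\ref{L:height} is a weak form of a formula of de Jong--Shokrieh \cite{dJS}.

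\subsection*{Open questions}

We do not settle the following problems.
\begin{enumerate}
\item How do the components of $\cP_o$ meet, and when can $\cP$ be chosen regular?
\item Does Theorem~\ref{ThmB} survive wild ramification? Our arguments use that the residue characteristic is zero.
\item What is the best constant in Theorem~\ref{ThmD}? Is there a similar bound, depending only on $\kappa(Y)$, when $\kappa(Y)>1$?
\end{enumerate}

\subsection*{Outline of the paper}

Section~\ref{S:models} turns the description of a minimal model into a minimization problem for valuations. Section~\ref{S:jumps} recalls the jumps. We solve the minimization problem in Section~\ref{S:comp}, and we draw the numerical consequences in Section~\ref{S:table}. Section~\ref{S:cJ} treats compactified Jacobians, and Section~\ref{S:Iitaka} treats pluricanonical systems.

\section{Models and discrepancies}\label{S:models}

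Let $R=\CC[[t]]$ and $R_N=\CC[[t^{1/N}]]$. The Galois group of $K_N/K$ is $\mu_N$. We denote by $\A_N$ the N\'eron model of $A_{K_N}$, and by $\omega_N$ a generator of its $R_N$-module of invariant $g$-forms. We write $\A=\A_1$ and $\omega=\omega_1$, and we also regard $\omega$ as a nowhere vanishing $g$-form on the torsor $P$.

A \emph{model} of $P$ is a normal, flat, separated $R$-scheme of finite type with generic fibre $P$. A \emph{vertical divisor} $E$ is a component of the special fibre of some model, identified with its valuation on $K(P)$. We set
\[
N_E:=\ord_E(t),\qquad \nu_E:=\ord_E(\omega),
\]
where $\omega$ is viewed as a rational section of the canonical sheaf relative to $R$. Taking infima over all vertical divisors, we define
\[
\nu(P):=\inf_E\frac{\nu_E}{N_E},\qquad w(P):=\inf_E\frac{\nu_E+1}{N_E}.
\]

\begin{definition}
A proper model $\cP$ is \emph{K-trivial of slope} $a\in\QQ$ if $\dv(\omega)=a\,\cP_o$. A \emph{minimal model} is a projective model with terminal singularities and numerically trivial canonical class.
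\end{definition}

Every torsor $P$ has a minimal model; see \cite[(16.5)]{Kol} and the references there.

\begin{lemma}\label{L:discr}
Every minimal model is K-trivial. If $\cP$ is a K-trivial model of slope $a$, then:
\begin{enumerate}[(i)]
\item $\cP$ is canonical if and only if $a=\nu(P)$.
\item $\cP$ is terminal if and only if the components of $\cP_o$ are exactly the vertical divisors with $\nu_E/N_E=\nu(P)$.
\item $\cP$ is log canonical if and only if $a\leq w(P)$. In that case $\lct(\cP,\cP_o)=w(P)-a$.
\end{enumerate}
\end{lemma}
\begin{proof}
On a minimal model, let $a$ be the largest number for which $Z=\dv(\omega)-a\,\cP_o$ is effective. Then $Z$ is $\QQ$-Cartier and numerically trivial, and its support omits a component of $\cP_o$. The fibre $\cP_o$ is connected. If $Z\neq0$, some curve in $\cP_o$ would therefore meet $Z$ without lying in it, which is impossible. Hence $Z=0$.

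Now let $\cP$ be K-trivial of slope $a$. Exceptional divisors whose centre meets the smooth generic fibre have positive discrepancy. A vertical divisor $E$ has discrepancy $\nu_E-aN_E$, which vanishes if $E$ is a component of $\cP_o$. With respect to the pair $(\cP,x\,\cP_o)$, its discrepancy is $\nu_E-(a+x)N_E$. The three assertions follow.
\end{proof}

\section{Jumps}\label{S:jumps}

The material of this section is due to Edixhoven \cite{Edi} and Halle--Nicaise \cite{HN}. It rests on two facts.
\begin{itemize}
\item The lattice $\Lie(\A_N)$ consists of the invariants of $\mathrm{Gal}(K_{NN'}/K_N)$ in $\Lie(\A_{NN'})$ \cite[Thm.~4.2]{Edi}.
\item Let $T$ be the monodromy on the Tate module of $A$. There is an integer $n\geq 1$ such that $A_{K_N}$ is semistable, or equivalently $T^N$ is unipotent, if and only if $n\mid N$. The identity component of $\A_n$ commutes with further base change. Moreover $(T^n-1)^2=0$, and $r:=\rk(T^n-1)$ is the toric rank of the special fibre of $\A_n$ \cite[Exp.~IX]{SGA7}.
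\end{itemize}

\begin{lemmadef}\label{LD:jumps}
There are rational numbers $j_1,\ldots,j_g\in[0,1)$, called the \emph{jumps} of $A$, with the following properties.
\begin{enumerate}[(i)]
\item Up to a unit, $\omega_N=t^{F(N)/N}\omega$, where
\[
F(N):=\sum_i\lfloor Nj_i\rfloor=Nc-c(N)
\]
is the length of the $R_N$-module $\Lie(\A_N)/(\Lie(\A)\otimes R_N)$.
\item The jumps of $A_{K_N}$ are the numbers $\{Nj_i\}$.
\item The characteristic polynomial of $T$ has integer coefficients, and its roots are the $2g$ numbers $\exp(\pm2\pi\sqrt{-1}\,j_i)$. In particular, $n$ is the least common denominator of the jumps.
\end{enumerate}
\end{lemmadef}
\begin{proof}
Choose an $R_n$-basis $e_1,\ldots,e_g$ of $\Lie(\A_n)$ consisting of eigenvectors for $\mu_n$. Define $j_i\in\frac1n\ZZ\cap[0,1)$ by requiring $t^{j_i}e_i$ to be invariant. The $e_i$ are also a basis of $\Lie(\A_{nN})$. Taking invariants, we see that the vectors $t^{\{Nj_i\}/N}e_i$ are a basis of $\Lie(\A_N)$. This proves (i) and (ii).

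The identity component $G$ of the special fibre of $\A_n$ is an extension of an abelian variety $B$ by a torus with cocharacter lattice $\Lambda$. By \cite[Exp.~IX]{SGA7}, the characteristic polynomial of $T$ is that of a generator of $\mu_n$ acting on $\Lambda\oplus H_1(B,\ZZ)\oplus\Lambda^\vee$. The complexification of this lattice is the sum of $\Lie G$ and its complex conjugate, which gives (iii).
\end{proof}

We denote by $u$ the number of nonzero jumps. By (iii) and \cite{LO}, it is the \emph{unipotent rank} of $A$, that is, the dimension of the unipotent part of the special fibre of $\A$.

Every sufficiently divisible $N$ is admissible and has $c(N)=0$. Since $(1-c(N))/N\leq1/N$, the maximum in \eqref{E:beta} exists and is positive, and $M$ is finite.

\section{The components of a minimal model}\label{S:comp}

If $N$ is admissible, then $P_{K_N}\cong A_{K_N}$ has a N\'eron model $\N_N\cong\A_N$, and the Galois action of $\mu_N$ on $P_{K_N}$ extends to it. We call the components of its special fibre the \emph{N\'eron components of level $N$}. Each of them restricts to a vertical divisor of $P$, namely its image in the model $\N_N/\mu_N$.

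\begin{proposition}\label{P:order}
\leavevmode
\begin{enumerate}[(i)]
\item Let $E$ be a vertical divisor and put $N=N_E$. Then $N$ is admissible and
\[
\nu_E\geq N-1-F(N).
\]
Equality holds if and only if $E$ is the restriction of a N\'eron component of level $N$.
\item Let $N$ be admissible, and let $E$ be the restriction of a N\'eron component of level $N$. Then $N_E$ divides $N$, and
\[
\frac{\nu_E+1}{N_E}=1-\frac{F(N)}{N}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i). Choose a regular affine neighbourhood $U$ of the generic point of $E$ on which $E=\{\pi=0\}$ is smooth and $t=\epsilon\pi^N$, with $\epsilon$ a unit. Let $U'\to U$ be the \'etale cover obtained by adjoining an $N$-th root $z$ of $\epsilon$. Setting $t^{1/N}=z\pi$ makes $U'$ an $R_N$-scheme with generic fibre $U_{K_N}$. Its special fibre is \'etale over $E$, so $U'$ is smooth over $R_N$. By Hensel's lemma, $N$ is admissible.

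The extensions of $E$ to $K_N(P)$ are the components $E'$ of the special fibre of $U'$. Let $\nu_{E'}$ be the order of $\omega$ along $E'$ as a section of $\Omega^g_{U'/R_N}$. The different of $R_N/R$ has exponent $N-1$, and $U'\to U$ is \'etale. Hence
\begin{equation}\label{E:diff}
\nu_E=\nu_{E'}+N-1.
\end{equation}
The N\'eron mapping property gives a birational morphism $U'\to\N_N$. The pull-back of $\omega_N$ vanishes along $E'$ to some order $b\geq0$, and $\nu_{E'}=b-F(N)$. We have $b=0$ exactly when this morphism is \'etale at the generic point of $E'$. Since the morphism is birational, this means that $E'$ is a N\'eron component.

Part (ii). Let $E''$ be the given N\'eron component, and let $e$ be its ramification index over $E$. Then $N=\ord_{E''}(t)=eN_E$. Let $E'$ be the restriction of $E''$ to $K_{N_E}(P)$. By the proof of (i), $E'$ lies on a smooth $R_{N_E}$-scheme $U'$. Therefore $E''$ is the corresponding component on the smooth $R_N$-scheme $U'\otimes R_N$, and
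\[
e\,\nu_{E'}=\nu_{E''}=-F(N).
\]
Now \eqref{E:diff} gives $\nu_E+1=N_E-F(N)/e$, as required.
\end{proof}

\begin{theorem}\label{T:comp}
We have
\begin{equation}\label{E:nu}
\nu(P)=1-c-\beta,\qquad w(P)=1-c.
\end{equation}
Let $\cP$ be a minimal model of $P$. Restriction of valuations gives a bijection
\[
\coprod_{N\in M}\{\text{N\'eron components of level }N\}/\mu_N\ \xrightarrow{\ \cong\ }\ \{\text{components of }\cP_o\},
\]
under which the level becomes the multiplicity. Moreover $\lct(\cP,\cP_o)=\beta$.
\end{theorem}
\begin{proof}
For every $N$ we have
\begin{equation}\label{E:ident}
\frac{N-1-F(N)}{N}=1-c-\frac{1-c(N)}{N}.
\end{equation}
Proposition~\ref{P:order}(i) thus gives $\nu_E/N_E\geq1-c-\beta$ for every vertical divisor $E$. Equality holds exactly when $N_E\in M$ and $E$ is the restriction of a N\'eron component of level $N_E$.

Conversely, let $N\in M$, and let $E$ be the restriction of a N\'eron component of level $N$. By Proposition~\ref{P:order}(ii) and \eqref{E:ident},
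\[
\frac{\nu_E}{N_E}=1-c-\beta+\frac1N-\frac1{N_E},\qquad N_E\leq N.
\]
Comparing with the lower bound just proved, we get $N_E=N$ and $\nu_E/N_E=1-c-\beta$. This computes $\nu(P)$ and identifies the divisors that attain it. Two valuations of $K_N(P)$ have the same restriction to $K(P)$ if and only if they are conjugate under $\mu_N$. The bijection now follows from Lemma~\ref{L:discr}(ii).

Proposition~\ref{P:order}(i) also gives $(\nu_E+1)/N_E\geq1-F(N_E)/N_E\geq1-c$. Part (ii), applied to an admissible multiple of $n$, shows that this bound is attained. Hence $w(P)=1-c$, and $\lct(\cP,\cP_o)=w(P)-\nu(P)=\beta$.
\end{proof}

\begin{corollary}\label{C:Neron}
Let $\cP$ be a minimal model of $P=A$. Then $\nu(A)\leq0$, and the following are equivalent:
\begin{enumerate}[(a)]
\item $c<1$;
\item $\nu(A)=0$;
\item $\cP_o$ has a component of multiplicity one;
\item the N\'eron model $\A$ is an open subset of $\cP$.
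\end{enumerate}
\end{corollary}
\begin{proof}
Every $N$ is admissible, so $\nu(A)$ is the minimum of \eqref{E:ident}. Its value at $N=1$ is $0$. Hence $\nu(A)\leq 0$, and both (b) and (c) say that $1\in M$. If $1\in M$, then $1-c=\beta>0$. If $c<1$, then the integer $F(N)\leq Nc$ is at most $N-1$ for every $N$, so $\nu(A)=0$.

Clearly (d) implies (c). The converse follows from \cite[Cor.~19]{Kol}, by which the smooth locus of $\cP$ over $R$ is either $\A$ or $A$.
\end{proof}

\begin{example}
An elliptic curve of type $II^*$ has jump $5/6$, so $\beta=1/6$ and $M=\{1,\ldots,6\}$. Over $K_1,\ldots,K_6$ its types are $II^*,IV^*,I_0^*,IV,II,I_0$. The numbers of Galois orbits of N\'eron components are $1,2,2,2,1,1$. We recover the multiplicities $1,2,2,3,3,4,4,5,6$ of the diagram $\wt E_8$.
\end{example}

\section{Kodaira's table}\label{S:table}

If $N\in M$, then $c(N)=1-N\beta<1$. We therefore need to know the collections of jumps whose sum is less than one.

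A \emph{block of order} $e\geq3$ is a set of fractions $a/e\in(0,1)$ in lowest terms that contains exactly one member of each pair $\{a/e,1-a/e\}$. The only block of order $2$ is $\{1/2\}$. The \emph{weight} of a block is the sum of its elements.

By Lemma-Definition~\ref{LD:jumps}(iii), the multiplicities of $a/e$ and $1-a/e$ among the jumps have a sum that is independent of $a$. Hence the multiset of nonzero jumps is a union of blocks.

Conversely, every union of blocks occurs. Indeed, a block of order $e\geq3$ is a CM type of $\QQ(\zeta_e)$. Twisting the corresponding complex abelian variety by $K_e/K$, through a suitable identification of $\mu_e$ with $\langle\zeta_e\rangle$, realizes the block. For $e=2$ we take a quadratic twist of a constant elliptic curve. Products then realize unions.

\begin{lemma}\label{L:blocks}
The blocks of weight less than $1$ are those in the following table, where we list numerators.
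\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l||c|l|l}
e&\text{blocks}&\text{weights}&e&\text{blocks}&\text{weights}\\ \hline
2&(1)&\frac12&9&(1,2,4),\ (1,2,5)&\frac79,\ \frac89\\
3&(1),\ (2)&\frac13,\ \frac23&10&(1,3),\ (1,7)&\frac25,\ \frac45\\
4&(1),\ (3)&\frac14,\ \frac34&12&(1,5),\ (1,7)&\frac12,\ \frac23\\
5&(1,2),\ (1,3)&\frac35,\ \frac45&14&(1,3,5),\ (1,3,9)&\frac9{14},\ \frac{13}{14}\\
6&(1),\ (5)&\frac16,\ \frac56&15&(1,2,4,7)&\frac{14}{15}\\
7&(1,2,3)&\frac67&18&(1,5,7),\ (1,5,11)&\frac{13}{18},\ \frac{17}{18}\\
8&(1,3),\ (1,5)&\frac12,\ \frac34&&&
\end{array}
\]
\end{lemma}
\begin{proof}
For $e\geq3$, the lightest block of order $e$ has as numerators the $\varphi(e)/2$ positive integers $a<e/2$ prime to $e$. If $4\mid e$, this set is stable under $a\mapsto e/2-a$. The weight is then $\varphi(e)/8$, which leaves $e=4,8,12$.

Otherwise $e=f$ or $e=2f$, with $f\geq3$ odd. Put $k=\varphi(f)/2$. A sum of $k$ distinct positive integers is at least $k^2/2$, and it is at least $k^2$ if they are odd. In both cases the weight is at least $\varphi(f)^2/(8f)$.

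The function $\varphi(f)^2/f$ is multiplicative. Its values at $3,5,7,9$ are $\frac43,\frac{16}5,\frac{36}7,4$, and it exceeds $8$ at every other odd prime power. This leaves $f\in\{3,5,7,9,15,21\}$. The lightest blocks of orders $21$, $30$ and $42$ have weights $\frac{30}{21}$, $\frac{32}{30}$ and $\frac{66}{42}$. For the remaining orders one lists the blocks directly.
\end{proof}

Consider the following set of $35$ rational numbers:
\begin{equation}\label{E:B}
\begin{aligned}
\B:={}&\left\{1,\tfrac56,\tfrac34,\tfrac23,\tfrac7{12},\tfrac12,\tfrac5{12},\tfrac13,\tfrac14,\tfrac16,\tfrac1{12}\right\}\\
&\cup\left\{\tfrac35,\tfrac{13}{30},\tfrac25,\tfrac7{20},\tfrac4{15},\tfrac7{30},\tfrac15,\tfrac{11}{60},\tfrac3{20},\tfrac1{10},\tfrac1{15},\tfrac1{30},\tfrac1{60}\right\}\\
&\cup\left\{\tfrac5{14},\tfrac4{21},\tfrac17,\tfrac3{28},\tfrac1{14},\tfrac1{42}\right\}
\cup\left\{\tfrac5{18},\tfrac29,\tfrac19,\tfrac1{18},\tfrac1{36}\right\}.
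\end{aligned}
\end{equation}
Note that $\B\subset\frac1{1260}\ZZ\cap[\frac1{60},1]$.

\begin{corollary}\label{C:small}
If $c<1$, then $1-c\in\B$, $u\leq5$ and $n\mid2520$. Every element of $\B$ occurs in this way.
\end{corollary}
\begin{proof}
Every order in the table divides $2520$. The elements of each block in the table have average at least $1/6$, so $u<6$.

The blocks of orders $2,3,4,6,8,12$ contribute $k/12$ to $c$, where $k$ can be any of $0,2,3,\ldots,11$. Two of the other blocks have total weight at least $1$, unless both have weight $2/5$. Hence the possible values of $c$ are the sums $x+k/12<1$ with
\[
x\in\left\{0,\tfrac25,\tfrac35,\tfrac45,\tfrac9{14},\tfrac{13}{18},\tfrac79,\tfrac67,\tfrac89,\tfrac{13}{14},\tfrac{14}{15},\tfrac{17}{18}\right\}.
\]
Subtracting these sums from $1$ gives \eqref{E:B}.
\end{proof}

\begin{theorem}\label{T:table}
Let $\cP$ be a minimal model of $P$, and let $d=\gcd M$.
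\begin{enumerate}[(i)]
\item For every $N\in M$, we have $N\beta\in\B$ and $n\mid2520N$.
\item The numbers $1260\,d\beta$ and $d\,\nu(P)$ are integers, and $\beta\leq1/d$.
\item We have $\max M\leq60\min M$ and $\max M\leq1260\,d$.
\item The integer $d$ is admissible. If $\cP$ is regular, then $d\in M$.
\item If $1\in M$, then $u\leq5$. If $d=1$, then $u\leq20$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) is Corollary~\ref{C:small} applied to $A_{K_N}$, whose conductor is $c(N)=1-N\beta$.

For $N\in M$, the number $1260N\beta$ is an integer by (i). So is $N\nu(P)$, which equals $\nu_E$ for any component $E$ of multiplicity $N$. Since $d$ is an integral combination of elements of $M$, and $N\beta\leq1$, we get (ii). Part (iii) follows from the inequalities $\frac1{60}\leq N\beta\leq1$ and $\beta\geq1/(1260d)$.

Part (iv). By restriction and corestriction, the class of $P_{K_d}$ in $H^1(K_d,A)$ is killed by $N/d$ for every $N\in M$. It is therefore zero. The closure in $\cP$ of a $K_d$-point has intersection number at most $d$ with $\cP_o$. If $\cP$ is regular, each component of $\cP_o$ is Cartier, so any component met by this closure has multiplicity at most $d$.

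Part (v). The first assertion is contained in Corollary~\ref{C:small}. If $d=1$, then $n\mid2520$ by (i). For each $\ell\in\{2,3,5,7\}$, choose $N_\ell\in M$ prime to $\ell$. The denominator of a nonzero jump $j$ is divisible by one of these primes $\ell$, and then $\{N_\ell j\}\neq0$. Each $A_{K_{N_\ell}}$ has at most $5$ nonzero jumps, so $u\leq20$.
\end{proof}

In particular, only finitely many multisets of nonzero jumps occur for non-multiple fibres, in all dimensions together.

\begin{proposition}\label{P:Kollar}
If $g\leq2$ and $d=1$, then $1\in M$. For every $g\geq3$, there is an abelian variety of dimension $g$ with $M=\{2,3,6\}$.
\end{proposition}
\begin{proof}
Assume that $d=1$ and $1\notin M$. By Theorem~\ref{T:table}, the torsor is trivial and $\nu(P)\in\ZZ$. Corollary~\ref{C:Neron} then gives $\nu(P)\leq-1$. For $N\in M$, equations \eqref{E:nu} and \eqref{E:ident} yield $F(N)\geq2N-1$. Since $F(N)\leq g(N-1)$, we must have $g\geq3$.

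For the example, take the product of elliptic curves of types $IV^*,IV^*,I_0^*$ and a constant abelian variety of dimension $g-3$. The nonzero jumps are $\frac23,\frac23,\frac12$. The function $c(N)$ has period $6$, and its values at $N=1,\ldots,6$ are
\[
\tfrac{11}6,\quad\tfrac23,\quad\tfrac12,\quad\tfrac43,\quad\tfrac76,\quad0.
\]
Hence $\beta=1/6$ and $M=\{2,3,6\}$.
\end{proof}

\begin{example}\label{Ex:sharp}
Both bounds in Theorem~\ref{T:table}(iii) are attained with $P=A$.
\begin{enumerate}
\item Take $g=4$ and jumps $\frac1{10},\frac3{10},\frac14,\frac13$. Then $c=\frac{59}{60}$, so $1\in M$ and $\beta=\frac1{60}$. Since $c(60)=0$, we also have $60\in M$.
\item For $q\in\{4,5,7,9\}$, the table contains a block of order $q$ and weight $1-1/q$. Multiply its numerators by the inverse of $1260/q$ modulo $q$. Let $A$ have the four resulting blocks as jumps, so that $g=9$. By construction $c(1260/q)=1-1/q$ for each $q$. The Chinese remainder theorem gives $c\equiv-1/1260$ modulo $\ZZ$, and hence $c(N)\geq1-N/1260$ for every $N\geq1$. Thus $\beta=1/1260$ and
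\[
M\supseteq\{140,180,252,315,1260\}.
\]
These integers have greatest common divisor $1$.
\end{enumerate}
\end{example}

\section{Singularities of V-compactified Jacobians}\label{S:cJ}

Let $X\to\Spec R$ be a flat projective family of connected reduced curves with planar singularities, whose generic fibre is smooth of genus $g\geq1$. Let $A$ be the Jacobian of $X_K$. The surface $X$ is normal and Gorenstein, and every component of $X_o$ is met by a section through the smooth locus.

Choose a resolution $\rho:\wt X\to X$, and let $p_g(X)$ be the length of $R^1\rho_*\cO_{\wt X}$. It vanishes if and only if $X$ has at worst Du Val singularities. The identity component of $\A$ is $\Pic^0_{\wt X/R}$ by \cite[Sec.~9.5, Thm.~4]{Neron}. The Leray spectral sequence therefore gives an exact sequence
\begin{equation}\label{E:Lie}
0\to\Lie(\Pic^0_{X/R})=H^1(X,\cO_X)\to\Lie(\A)\to H^0(X,R^1\rho_*\cO_{\wt X})\to0.
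\end{equation}

Let $\s$ be a V-stability condition on $X/R$. We use the following results from \cite[Thms.~A, B, C and Secs.~6, 8]{FPV}.
\begin{itemize}
\item The $\s$-semistable rank-one torsion-free sheaves form an open substack $\ov\J$ of the stack of all such sheaves. Line bundles are dense in its special fibre.
\item The stack $\ov\J$ has a good moduli space $\ov J=\ov J_{X/R}(\s)$, proper and flat over $R$ with reduced fibres. It is a scheme, because of the sections mentioned above.
\item If $\s$ is general, then $\ov\J\to\ov J$ is a $\mathbb G_m$-gerbe.
\end{itemize}
A section of $X$ identifies the generic fibre of $\ov J$ with $A$.

\begin{theorem}\label{T:cJ}
The scheme $\ov J$ is a K-trivial model of $A$ of slope $p_g(X)$. It is canonical if and only if $c+p_g(X)<1$, and it is log canonical if and only if $c+p_g(X)\leq1$.
\end{theorem}
\begin{proof}
The scheme $\ov J$ is normal, since it is flat over $R$ with smooth generic fibre and reduced special fibre.

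Let $V$ be the open subset of the Picard space $\Pic_{X/R}$ formed by the $\s$-semistable line bundles. It is smooth over $R$, and $V\to\ov J$ is an isomorphism on generic fibres. The map $\ov\J\to\ov J$ is surjective, so each component $E$ of $\ov J_o$ is dominated by a component of $V_o$. The local rings at the two generic points are discrete valuation rings of the same field, and one dominates the other. They therefore coincide.

By Hensel's lemma, each component of the special fibre of $\Pic_{X/R}$ is met by a section. Thus $E$ is a translate, by a point of $A(K)$, of the special fibre $E_0$ of $\Pic^0_{X/R}$. The form $\omega$ is invariant, so $\nu_E=\nu_{E_0}$. By \eqref{E:Lie}, $\nu_{E_0}=p_g(X)$. This proves the first assertion.

By Lemma~\ref{L:discr}, $\ov J$ is canonical if and only if $p_g(X)=\nu(A)$. By Corollary~\ref{C:Neron}, this means that $p_g(X)=0$ and $c<1$. Likewise, $\ov J$ is log canonical if and only if $p_g(X)\leq w(A)=1-c$.
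\end{proof}

Assume from now on that $X$ is regular. At each singular point of $X_o$, the function $t$ defines an isolated singularity $f(x,y)$. We normalize its spectral numbers $\alpha$ to lie in $(0,2)$. Its \emph{spectral genus} \cite{EF} is
\[
\wt p(f):=\sum_{\alpha<1}(1-\alpha)=\int_0^1\#\{\alpha\leq z\}\,dz.
\]
We use three properties of the spectrum.
\begin{itemize}
\item The spectral numbers of $f(x,y)-s^N$ are the sums $\alpha+k/N$ with $0<k<N$ \cite{SS}.
\item The geometric genus of an isolated hypersurface singularity of dimension two is the number of its spectral numbers that are at most $1$ \cite{Sai}.
\item The number of spectral numbers in an interval $(z-1,z]$ cannot increase under deformation \cite{Ste}. Hence $\wt p$ cannot increase either.
\end{itemize}

\begin{theorem}\label{T:ADE}
Assume that $X$ is regular.
\begin{enumerate}[(i)]
\item $\ov J$ is canonical if and only if all the singularities of $X_o$ appear in \eqref{E:ADE} and the sum of their weights is less than $1$.
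\item If $\s$ is general, then $\ov J$ is terminal if and only if
\[
\sum_f\sum_{\alpha<1}\lfloor N(1-\alpha)\rfloor\leq N-2\quad\text{for every }N\geq2,
\]
where $f$ runs over the singularities of $X_o$. This holds whenever $\sum_f\wt p(f)<1/2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply \eqref{E:Lie} to $X$ and to $X\otimes R_N$. The singularities of the latter surface have equations $f(x,y)=s^N$. We obtain
\begin{equation}\label{E:spec}
F(N)=p_g(X\otimes R_N)=\sum_f\sum_{\alpha<1}\lfloor N(1-\alpha)\rfloor.
\end{equation}
Dividing by $N$ and letting $N\to\infty$ gives $c=\sum_f\wt p(f)$.

Part (i). A simple singularity with Coxeter number $h$ and exponents $m_i$ has spectral numbers $\frac12+\frac{m_i}h$. This gives the values in \eqref{E:ADE}, and also $\wt p(A_9)=\wt p(D_9)=1$. Every other simple singularity deforms to $A_9$ or to $D_9$.

A non-simple singularity either has multiplicity at least $4$, or has an equation in the ideal $(x,y^2)^3$ for suitable coordinates. It therefore deforms to a singularity of type $\wt E_7$ or $\wt E_8$. Their spectral numbers less than $1$ are $\frac12,\frac34,\frac34$ and $\frac12,\frac23,\frac56$ respectively, so both have $\wt p=1$. Thus $\wt p\geq1$ outside \eqref{E:ADE}, and Theorem~\ref{T:cJ} gives (i).

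Part (ii). A point of $A(K)$ extends to a section of $\ov J$. This section lifts to the gerbe $\ov\J$, because $R$ is strictly henselian. The resulting sheaf is maximal Cohen--Macaulay of rank one on the regular surface $X$, so it is a line bundle. Hence every translate of $E_0$ is a component of $\ov J_o$. In other words, the components of $\ov J_o$ are exactly the N\'eron components of level $1$.

By Lemma~\ref{L:discr}(ii) and Theorem~\ref{T:comp}, $\ov J$ is terminal if and only if $M=\{1\}$. By \eqref{E:ident}, this means that $F(N)\leq N-2$ for all $N\geq2$, and we conclude by \eqref{E:spec}. If $c<1/2$, then $F(N)<N/2\leq N-1$ for $N\geq2$.
\end{proof}

\begin{example}
Let $X$ be regular. If the singularities of $X_o$ are $k$ cusps and any number of nodes, then $\ov J$ is canonical exactly when $k\leq5$, and log canonical exactly when $k\leq6$.

If instead the singularities are $A_3$, $A_4$ and $D_4$, then $c=\frac{59}{60}$ and $c(60)=0$. In this case $\ov J$ is canonical with reduced special fibre, while every minimal model of its generic fibre has a component of multiplicity $60$.
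\end{example}

\section{Pluricanonical systems of abelian fibrations}\label{S:Iitaka}

In this section, $C$ is a smooth projective complex curve, $A$ is an abelian variety over $\CC(C)$, and $P$ is an $A$-torsor. Completing at a point $p\in C$ gives local invariants
\[
c_p,\ \beta_p,\ M_p,\ d_p,\ n_p,\ r_p,\ u_p,\qquad\nu_p=1-c_p-\beta_p.
\]
If $\beta_p=1$, then $M_p=\{1\}$ and $A$ is semistable at $p$. This is the case for almost all $p$. Otherwise $\beta_p\leq5/6$, by Theorem~\ref{T:table}(i).

Let $\lambda$ be the line bundle on $C$ of invariant top forms of the N\'eron model of $A$. We define
\[
h:=\deg\lambda-\sum_pc_p,\qquad D:=K_C+\lambda+\sum_p\nu_p\,p,
\]
so that
\begin{equation}\label{E:degD}
\deg D=h+\delta,\qquad\text{where }\delta:=2g(C)-2+\sum_p(1-\beta_p).
\end{equation}
By Lemma-Definition~\ref{LD:jumps}(i), the number $h$ is multiplied by the degree when we pass to a finite cover of $C$. In particular, $h=0$ if $A$ is isotrivial. Moreover $h$ is invariant under isogeny, since isogenies induce \'etale maps of N\'eron models in characteristic zero.

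\subsection{A lower bound for the height}

The number $I(Q)$ in the next proof is the tropical moment that appears in \cite{dJS}. We give a direct argument for the inequality that we need.

\begin{lemma}\label{L:height}
We have $\displaystyle h\geq\frac1{18}\sum_p\frac{r_p}{n_p}$.
\end{lemma}
\begin{proof}
Replacing $A$ by $(A\times A^\vee)^4$ multiplies both sides by $8$. By Zarhin's trick \cite{Zar}, we may therefore assume that $A$ is principally polarized.

Let $t$ be a local coordinate at $p$, and put $s=t^{1/n_p}$. In a suitable symplectic basis, the period matrix has the form
\[
\tau(s)=\frac{\log s}{2\pi\sqrt{-1}}\,Q_p+(\text{a holomorphic function of }s).
\]
Here $Q_p$ is a positive definite integral matrix of size $r_p$, bordered by zeros. Write $Q[x]=x^tQx$, and set
\[
m_Q(x):=\min_{k\in\ZZ^g}Q[x+k],\qquad I(Q):=\int_{\RR^g/\ZZ^g}m_Q(x)\,dx.
\]

\un{Step 1:} $I(Q_p)\geq r_p/18$.

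Assume that $r_p>0$. The number $I(Q_p)$ is the mean of $|x|^2$ over the Voronoi cell of an integral lattice of rank $r_p$. This cell has volume at least $1$, so the uniform distribution on it has nonnegative entropy. Among distributions with a given mean of $|x|^2$, a Gaussian has the largest entropy. Hence $\frac{r_p}2\log(2\pi\mathrm e\,I(Q_p)/r_p)\geq0$. We conclude because $2\pi\mathrm e<18$.

\un{Step 2:} $h\geq\sum_pI(Q_p)/n_p$.

Both sides are multiplied by the degree under a finite cover. We may thus assume that $A$ is semistable, so that $h=\deg\lambda$ and $n_p=1$. Fix an even integer $\ell$ and put $e=8\ell^2$. For $(a,b)\in\frac1\ell\ZZ^{2g}$, consider the theta constant
\[
\theta_{a,b}(\tau)=\sum_{k\in\ZZ^g}\exp\big(\pi\sqrt{-1}\,\tau[k+a]+2\pi\sqrt{-1}\,(k+a)^tb\big).
\]
The power $\theta_{a,b}^e$ depends only on $(a,b)$ modulo $\ZZ^{2g}$. By the transformation formula \cite[Ch.~V]{Igu}, the group $\mathrm{Sp}_{2g}(\ZZ)$ permutes these powers, with the automorphy factor of weight $e/2$.

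Let $Z\subset\frac1\ell\ZZ^{2g}/\ZZ^{2g}$ be the set of characteristics whose theta constant does not vanish identically along the period map. It is stable under monodromy. Hence $\prod_{Z}\theta_{a,b}^e$ is a nonzero section of $\lambda^{e|Z|/2}$ over the locus of good reduction.

Near a point $p$ of bad reduction, $\lambda$ is generated by the form $dz_1\wedge\cdots\wedge dz_g$ attached to the above symplectic basis. For suitable $s_0,\epsilon>0$ and all $|s|\leq s_0$, we have
\[
\operatorname{Im}\tau(s)\geq\frac{\log(s_0/|s|)}{2\pi}\,Q_p+\epsilon\cdot\mathrm{Id}.
\]
It follows that $\theta_{a,b}(\tau(s))=O(|s|^{m_{Q_p}(a)/2})$. Our section therefore extends to $C$, and counting its zeros gives
\[
\deg\lambda\geq\sum_p\frac1{|Z|}\sum_{(a,b)\in Z}m_{Q_p}(a),
\]
where at each $p$ the set $Z$ is written in the corresponding basis.

The theta divisor of a fixed smooth fibre is closed and has measure zero. Hence $|Z|/\ell^{2g}\to1$ as $\ell\to\infty$, and the right-hand side tends to $\sum_pI(Q_p)$.
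\end{proof}

\subsection{A uniform bound}

\begin{proposition}\label{P:gap}
There is an absolute constant $\epsilon_0>0$ such that $\deg D>0$ implies $\deg D\geq\epsilon_0$.
\end{proposition}
\begin{proof}
Suppose that there is a sequence of triples $(C,A,P)$, with $A$ of arbitrary dimension, such that $0<\deg D<1$ and $\deg D\to0$. We pass to subsequences freely.

By Lemma~\ref{L:height} we have $h\geq0$, so $\delta<1$. Hence $g(C)\leq1$, and at most $17$ points have $\beta_p<1$. By Theorem~\ref{T:table}(i), the numbers $1-\beta_p$ lie in the set $\{1-b/N:b\in\B,\ N\geq1\}$, which satisfies the descending chain condition. So $\delta$ also lies in a fixed set with this property. As $\delta\leq\deg D\to0$, we may assume that $\delta\leq0$. Then
\begin{equation}\label{E:hpos}
0<h<3.
\end{equation}

Since $d_p\nu_p\in\ZZ$, bounded $d_p$ would give $\deg D$ a bounded denominator. There is therefore a point, which we call $\infty$, with $d_\infty\to\infty$. Now $\delta\leq0$ forces $C=\mathbb P^1$, and
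\[
\sum_p\Big(1-\frac1{d_p}\Big)\leq\sum_p(1-\beta_p)\leq2.
\]
We may thus assume that the points $p\neq\infty$ with $d_p>1$ are as in one of the following cases:
\begin{enumerate}[(a)]
\item there is exactly one such point $q$, and $d_q\to\infty$;
\item there are exactly two such points $q,q'$, and $d_q=d_{q'}=2$;
\item there is at most one such point $q$, and $d_q$ is constant.
\end{enumerate}

\un{Cases (a) and (b).} The named points, together with $\infty$, contribute $2-o(1)$ to $\sum_p(1-\beta_p)$. Hence $\beta_p=1$ at every other point, and $\delta\to0$. It follows that $h\to0$. By Lemma~\ref{L:height}, $A$ has good reduction at every other point.

In Case (b), the numbers $\beta_q$ and $\beta_{q'}$ tend to $1/2$ and lie in $\frac1{2520}\ZZ$, so they equal $1/2$. Each $N\in M_q$ is even and satisfies $N\beta_q\leq1$. Thus $M_q=\{2\}$ and $c_q(2)=0$, that is, $n_q\leq2$. Lemma~\ref{L:height} now gives $r_q=0$, and the same holds at $q'$. So $A$ acquires good reduction at $q$ and $q'$ on the double cover branched at these two points.

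In either case we obtain an abelian scheme over $\CC^*$. Its period map lifts to a holomorphic map from $\CC$ to the Siegel space, which is a bounded domain. The map is constant, so $h=0$. This contradicts \eqref{E:hpos}.

\un{Case (c).} For $p\neq\infty$, the integer $d_p$ is bounded. By Theorem~\ref{T:table}(i) and (iii), all these $n_p$ divide a fixed integer $L$. Lemma~\ref{L:height} and \eqref{E:hpos} give $\sum_{p\neq\infty}r_p\leq54L$.

Choose the local monodromies $T_p$, acting on the integral first homology of a smooth fibre, so that
\[
T_\infty\,T_q\prod_{p\neq q,\infty}T_p=1.
\]
We put $T_q=1$ if there is no point $q$. For $p\neq q,\infty$ we have $d_p=1$, so $u_p\leq20$ by Theorem~\ref{T:table}(v). Moreover $u_p=0$ if $\beta_p=1$. Since $\rk(T_p-1)\leq2u_p+r_p$, we get
\[
\rk(T_\infty^{-1}-T_q)\leq\sum_{p\neq q,\infty}\rk(T_p-1)\leq\varrho:=680+54L.
\]

The polynomial $\Phi(x)=(x^L-1)^2$ kills $T_q$. The image of $\Phi(T_\infty^{-1})-\Phi(T_q)$ lies in the sum of the subspaces $T_\infty^{-k}\operatorname{Im}(T_\infty^{-1}-T_q)$, for $0\leq k<2L$. Hence $\Phi(T_\infty^{-1})$ has rank at most $2L\varrho$. If an eigenvalue of $T_\infty$ has order $e$, then either $e\mid L$ or $\varphi(e)\leq2L\varrho$. So $n_\infty$ is bounded too.

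All the $c_p$ now have a bounded common denominator, and therefore so does $h$. By \eqref{E:hpos}, $h$ takes finitely many values. Then $\deg D=h+\delta$ lies in a set that satisfies the descending chain condition. This contradicts $0<\deg D\to0$.
\end{proof}

\begin{theorem}\label{T:Iitaka}
Let $Y$ be a smooth complex projective variety with $\kappa(Y)=1$. Assume that the geometric generic fibre of its Iitaka fibration is birational to an abelian variety. Then $|mK_Y|$ defines the Iitaka fibration for every integer $m\geq2+5/\epsilon_0$.
\end{theorem}
\begin{proof}
The case of curves is classical, so assume that $\dim Y\geq2$. After blowing up, the Iitaka fibration is a morphism $f:Y\to C$. Its generic fibre is birational to its Albanese torsor $P$.

A pluricanonical form on a regular proper scheme is regular if and only if it has nonnegative order along every divisor over that scheme. Therefore, over the completion at $p$, the form $t^a\omega^{\otimes m}$ is regular if and only if $aN_E+m\nu_E\geq0$ for every vertical divisor $E$. By \eqref{E:nu}, this means that $a\geq-m\nu_p$. Hence
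\[
H^0(Y,mK_Y)=H^0(C,\lfloor mD\rfloor).
\]
Since $\kappa(Y)=1$, we have $\deg D>0$, and so $\deg D\geq\epsilon_0$.

Let $k$ be the number of points with $d_p>1$. Only these points can have non-integral coefficients in $D$. Each has $\beta_p\leq1/2$, so \eqref{E:degD} gives $\deg D\geq2g(C)-2+k/2$. Consequently
\[
\deg\lfloor mD\rfloor\geq m\deg D-k\geq(m-2)\epsilon_0+4g(C)-4\geq2g(C)+1.
\]
Thus $\lfloor mD\rfloor$ is very ample, and $|mK_Y|$ defines $f$.
\end{proof}

\end{document}
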